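\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\BMO}{\textup{BMO}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}

\begin{document}

\title[Density of ancient solutions of the Navier-Stokes equations]{The Bardos-Tartar conjecture and the density of ancient solutions of the Navier-Stokes equations in critical spaces}
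\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the range of the solution operator of the Navier-Stokes equations. On every flat two-dimensional torus, and for every square integrable force, we prove that the data whose solutions exist for all negative times are dense in the energy norm. This settles the Bardos-Tartar conjecture for periodic flows; density was previously known in the norm of $H^{-1}$. For the unforced equations we prove density in every dimension $n\geq2$: each smooth periodic or Schwartz divergence-free field is a limit, with all derivatives, of values of mild ancient solutions. In particular, ancient data are dense in the critical mixed-norm Lebesgue spaces on the torus. The first proof combines a null structure of the nonlinear term with a degree argument. The second shows that the unstable sets of decaying Kolmogorov flows have a dense union.
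\end{abstract}

\maketitle

\section{Introduction and main results}

This paper shows that a divergence-free vector field is, up to an arbitrarily small error, the present state of a viscous flow with an infinite past. We consider the Navier-Stokes equations in dimension $n\geq2$,
\begin{equation}\label{NS}
\left\{
\begin{array}{ccl}
u_t-\Delta u+(u\cdot\nabla)u+\nabla P&=&f,\\
\dv u&=&0,
\end{array}\right.
\end{equation}
on a flat torus or on $\bR^n$. Here $u$ is the velocity, $P$ is the pressure and $f$ is a given force. A strong solution defined for all $t\leq0$ is called \emph{ancient}, and its value $u(0)$ is called an \emph{ancient datum}.

Let us first recall the known results. For $f=0$, Kato \cite{Kato} solved the Cauchy problem in the critical space $L_n(\bR^n)$, locally for large data and globally for small data. Koch and Tataru \cite{KT} treated small data in $\BMO^{-1}$, and Bourgain and Pavlovi\'c \cite{BP} proved ill-posedness in $\dot B^{-1}_{\infty,\infty}$. Our starting point is the work of Phan \cite{Phan}. He constructed the solution operator on the mixed-norm Lebesgue spaces $L_{p_1p_2\cdots p_n}(\bR^n)$ with $p_k\in(2,\infty)$ and
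\begin{equation}\label{crit}
\frac1{p_1}+\frac1{p_2}+\cdots+\frac1{p_n}=1,
\end{equation}
and showed in this way that anisotropic features of the data survive the evolution. We ask the converse question: which features does the evolution impose? Since solutions become analytic, the solution operator is not onto. The issue is whether a flow that has existed for a long time must avoid some open set of states.

In two dimensions this is an old problem. Let $H$ be the space of periodic, divergence-free $L_2$ fields with mean zero, let $f\in H$, and let $S(t):H\to H$ be the solution operator. The \emph{Bardos-Tartar conjecture}, which goes back to the 1973 paper \cite{BT} on backward uniqueness, states that $S(t)H$ is dense in $H$ for every $t>0$; see \cite{CFKM,GT,Vuk}. For the heat equation this is immediate, because trigonometric polynomials can be evolved backward. For \eqref{NS}, a fine structure seen at time $t$ may have to come from an exponentially large one at time $0$, so the nonlinear term is not a perturbation.

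The closest earlier result is due to Constantin, Foias, Kukavica and Majda \cite{CFKM}. They proved that ancient data are dense in $H$ for the norm of $H^{-1}$, which is one derivative weaker than the critical norm of $H$. Vukadinovi\'c \cite{Vuk} studied the question for filtered versions of \eqref{NS}, and other dissipative equations are discussed in \cite{GT}. The method of \cite{CFKM} depends on the enstrophy balance, which is lost when $n\geq3$. To the best of our knowledge, density in the norm of $H$ has remained open, and no density result was known for $n\geq3$.

We now fix some notation. We write $\bT^n=\bR^n/2\pi\bZ^n$, and $\bP$ denotes the Helmholtz-Leray projection. As in \cite{Phan}, $PL_{p_1\cdots p_n}$ is the space of divergence-free fields in $L_{p_1\cdots p_n}$. On a two-dimensional torus, a strong solution is one that lies in $C(I,H^1)\cap L_2(I,H^2)$ for each compact time interval $I$. For $f=0$, a solution is \emph{mild} if
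\[
u(t)=e^{(t-s)\Delta}u(s)-\int_s^te^{(t-\tau)\Delta}\bP\dv(u\otimes u)(\tau)\,d\tau\qquad\text{for all }s<t.
\]

Our first theorem proves the conjecture in a quantitative form.

\begin{theorem}\label{thm2d}
Consider \eqref{NS} on $\bR^2/\Lambda$, where $\Lambda$ is any lattice. Let $f\in L_\infty((-\infty,0),H)$ and $a\in H\cap C^\infty$. There is $N=N(\Lambda,f,a)$ such that for every $\mu\geq N$ there exist $\lambda\in[\mu,2\mu]$ and an ancient solution $u$ with
\[
\norm{u(0)-a}_{H^s}\leq N\lambda^{\frac{s-1}2}\log\lambda\quad(0\leq s\leq1),
\qquad \norm{u(t)}_{L_2}\leq Ne^{\lambda|t|}\quad(t\leq0).
\]
In particular, if $f\in H$ does not depend on time, then $\bigcap_{t>0}S(t)H$ is dense in $H$.
\end{theorem}

Our second theorem holds in all dimensions.

\begin{theorem}\label{thmnd}
Let $n\geq2$ and $f=0$. Let $a$ be a divergence-free field which either belongs to $C^\infty(\bT^n)$ and has mean zero, or belongs to the Schwartz class $\mathcal S(\bR^n)$. For every $m\in\mathbb N$ and $\epsilon>0$ there is a smooth mild solution $u$ on $\bR^n\times(-\infty,0]$, bounded on bounded time intervals, such that
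\[
\norm{u(0)-a}_{C^m(\bR^n)}+\norm{u(0)-a}_{\BMO^{-1}(\bR^n)}\leq\epsilon.
\]
In the first case $u$ is $2\pi$-periodic with mean zero. In both cases there are $c>0$ and $\kappa\in\mathbb N$ such that
\begin{equation}\label{past}
\lim_{t\to-\infty}\norm{u(t)-c\,e^{-\kappa^2t}\sin(\kappa x_2)e_1}_{L_\infty(\bR^n)}=0.
\end{equation}
\end{theorem}

For the mixed-norm spaces this has the following consequence.

\begin{corollary}\label{cor}
Let $n\geq2$, $f=0$, and let $p_1,\dots,p_n\in(1,\infty)$ satisfy \eqref{crit}.
\begin{itemize}
\item[(i)] Ancient data are dense in the mean-zero subspace of $PL_{p_1\cdots p_n}(\bT^n)$.
\item[(ii)] Every $a\in PL_{p_1\cdots p_n}(\bR^n)$ is a limit of ancient data in $\BMO^{-1}(\bR^n)$. If the norm of $a$ is small enough, the corresponding solutions can be taken smooth on $\bR^n\times\bR$.
\end{itemize}
\end{corollary}

\begin{remark} We comment on the scope of these results.
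\begin{itemize}
\item[(i)] By Theorem \ref{thmnd} and continuous dependence, every smooth unforced solution on $\bT^n\times[0,T]$ with mean zero is a $C^m$ limit of solutions that are smooth on $\bT^n\times(-\infty,T]$. Thus any behavior that is stable under small smooth perturbations of the data also occurs for a flow with an infinite past.
\item[(ii)] Liouville theorems, such as those of \cite{KNSS}, show that certain bounded ancient solutions are trivial. Theorem \ref{thmnd} shows that no such rigidity remains when exponential growth is allowed, even if the past is asymptotic to a single Fourier mode.
\item[(iii)] We do not treat no-slip boundaries, or forces when $n\geq3$. On $\bR^n$ our solutions do not decay at spatial infinity, which is why Corollary \ref{cor}(ii) uses the norm of $\BMO^{-1}$. Nothing is claimed about forward regularity for large data when $n\geq3$.
\end{itemize}
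\end{remark}

The two theorems have independent proofs. For Theorem \ref{thm2d} we prescribe the high Fourier modes in the distant past and the low modes at $t=0$. This boundary value problem, its solution by a topological argument, and the comparison of enstrophy with a multiple of energy follow \cite{CFKM}. The new step is an estimate for $u-\chi(t)a$, where the cutoff $\chi$ has \emph{integral zero}. The only dangerous term is the integral of $\chi$ against a quadratic expression, and a null structure shows that this expression is almost constant in time.

For Theorem \ref{thmnd} we start from the instability of Kolmogorov flow found by Meshalkin and Sinai \cite{MS}. We exhibit a mode whose growth rate is more than half of the rate allowed by the energy inequality. The nonlinear terms can then be integrated from $t=-\infty$, in the spirit of Grenier \cite{Grenier}, even when the mode is slowly modulated. As the resulting flow dies out, its Reynolds stress leaves a large-scale velocity behind. Three successive transfers of this kind reach every field. The transfer from high to low frequencies is the mechanism of \cite{BP}. It has recently been used to prove non-uniqueness \cite{CP,CDP}; see also \cite{CH} for global solutions with rough data. The successive enlargement of a set of attainable states is borrowed from control theory \cite{AS}.

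Section \ref{pre} contains the preliminary estimates. Theorem \ref{thm2d} is proved in Section \ref{sec2d}, which can be read on its own. Theorem \ref{thmnd} and Corollary \ref{cor} are proved in Section \ref{secnd}.

\section{Preliminaries on critical estimates and the Kolmogorov flow}\label{pre}

In this section $f=0$. We treat two settings together. In the \emph{periodic setting}, all functions of $x$ are $2\pi$-periodic and $\cB=C^\infty(\bT^n)$. In the \emph{whole space setting}, $\cB=C^\infty(\bT^n)+\mathcal S(\bR^n)$. Elements of $\cB$ are real-valued. The letter $N$ denotes constants that may change from line to line.

\subsection{Stability in a critical norm}
Let $\cF$ be the Banach algebra of functions $g(x)=\int e^{i\eta\cdot x}\,d\hat g(\eta)$, where $\hat g$ is a finite measure on $\bR^n$, with norm $\norm g_\cF=|\hat g|(\bR^n)$. The same notation is used for vector and matrix fields, and $(\dv R)_i=\sum_j\partial_jR_{ij}$. If $b\in\cB^l$ and $F$ is smooth, then $F(b)\in\cB$ and
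\begin{equation}\label{comp}
\norm{F(b)}_\cF\leq N(b)\norm F_{C^{n+1}},
\end{equation}
the last norm being taken over the closed convex hull of the range of $b$. Indeed, if $b'$ is the periodic part of $b$, we estimate $F(b')$ in $H^n(\bT^n)$ and $F(b)-F(b')$ in $H^n(\bR^n)$.

The symbol of $K(t)=e^{t\Delta}\bP\dv$ is continuous and is bounded by $|\eta|e^{-t|\eta|^2}$. Hence, using Minkowski's inequality for the second bound,
\begin{equation}\label{Kest}
\norm{K(t)R}_\cF\leq t^{-1/2}\norm R_\cF,\qquad
\norm{K(\cdot)R}_{L_2((0,\infty),\cF)}\leq\norm R_\cF.
\end{equation}
By the first bound and the usual contraction argument, a divergence-free $a\in\cF$ has a unique mild solution that is continuous in $\cF$, with lifespan at least $c\norm a_\cF^{-2}$. At positive times all its derivatives belong to $\cF$ and depend continuously on $a$. The second bound gives continuity in the critical norm used by Lei and Lin \cite{LL}.

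\begin{lemma}\label{stab}
Let $R_j\to R$ in $\cF$, and assume that $a_j=\bP\dv R_j$ and $a=\bP\dv R$ belong to $\cF$. If the solution $u$ with datum $a$ exists on $[0,T]$, then so does the solution $u_j$ with datum $a_j$ for large $j$, and $u_j\to u$ in $L_2((0,T),\cF)$.
\end{lemma}

\begin{proof}
Let $M=1+\sup_{[0,T]}\norm u_\cF$ and $h=(4M)^{-2}$. Put $y(t)=\norm{u_j-u}_{L_2((0,t),\cF)}$, with $y=0$ for $t\leq0$. While $u_j$ exists, \eqref{Kest} gives
\[
\begin{split}
y(t)&\leq\norm{R_j-R}_\cF+y(t)^2+2M\int_0^t\norm{u_j-u}_\cF\,ds\\
&\leq\norm{R_j-R}_\cF+y(t)^2+\tfrac12y(t)+2M\sqrt T\,y(t-h).
\end{split}
\]
As long as $y\leq1/4$, finitely many iterations yield $y\leq N(M,T)\norm{R_j-R}_\cF$. For large $j$, this bound holds on the whole interval of existence in $[0,T]$, by continuity. Blow-up at a time $T'\leq T$ would force $\norm{u_j(t)}_\cF\geq c(T'-t)^{-1/2}$, which is not square integrable.
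\end{proof}

Let $\cG$ be the set of values $u(0)$ of real mild solutions $u\in C((-\infty,0],\cF)$ that satisfy \eqref{past} for some $c$ and $\kappa$. We define
\[
\cT=\text{the closure in $\cF$ of }\{R\in\cF:\ R\text{ is a real matrix field and }\bP\dv R\in\cG\}.
\]
Our goal is to show that $\cT$ contains every symmetric matrix with entries in $\cB$. Note that $\cT$ is invariant under the addition of constant matrices. If $u$ is as in Lemma \ref{stab}, then
\begin{equation}\label{Rt}
u(t)=\bP\dv R(t),\qquad R(t)=e^{t\Delta}R-\int_0^te^{(t-s)\Delta}(u\otimes u)(s)\,ds.
\end{equation}
Since $\cG$ is invariant under the forward evolution, Lemma \ref{stab} shows that
\begin{equation}\label{inv}
R\in\cT\quad\Longrightarrow\quad R(t)\in\cT\quad\text{for }0\leq t\leq T.
\end{equation}

\subsection{Two-scale limits}
Let $\cW$ be the Banach algebra of functions
\[
U(x,y)=\sum_{k\in\frac15\bZ^n}U_k(x)e^{ik\cdot y},\qquad\norm U_\cW=\sum_k\norm{U_k}_\cF<\infty.
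\]
We denote by $\av U$ the mean in $y$. The parameter $\delta$ will be either $0$ or of the form $1/(5j)$ with $j\in\mathbb N$. For $\delta>0$, the map $U\mapsto U(x,x/\delta)$ from $\cW$ to $\cF$ has norm one. We define $\Delta_\delta$, $\bP_\delta\dv_\delta$ and $K_\delta(t)$ by evaluating the usual symbols at $k+\delta\eta$, where $\eta$ is dual to $x$. Then $\norm{K_\delta(t)}\leq t^{-1/2}$ on $\cW$. By dominated convergence, $e^{t\Delta_\delta}$ and $K_\delta(t)$ converge strongly as $\delta\to0$, locally uniformly for $t\geq0$ and for $t>0$ respectively.

Consider the equation
\begin{equation}\label{lift}
U_t-\Delta_\delta U+\bP_\delta\dv_\delta(U\otimes U)=0
\end{equation}
in the mild sense. For $\delta>0$, each solution gives the solution $\delta^{-1}U(x,x/\delta,t/\delta^2)$ of \eqref{NS}. For $\delta=0$, \eqref{lift} is the Navier-Stokes system in $y$, with $x$ as a parameter.

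\begin{lemma}\label{two}
Assume that $R^\delta\to R^0$ and $\bP_\delta\dv_\delta R^\delta\to\bP_0\dv_0R^0$ in $\cW$, and that $R^\delta(x,x/\delta)\in\cT$ for $\delta>0$. Assume also that the solution $U^0$ of \eqref{lift} with $\delta=0$ and datum $\bP_0\dv_0R^0$ is global and belongs to $L_2((0,\infty),\cW)$. Then
\[
R^\infty:=\av{R^0}-\int_0^\infty\av{U^0\otimes U^0}\,dt\in\cT.
\]
\end{lemma}

\begin{proof}
Fix $T>0$, and let $U^\delta$ solve \eqref{lift} with datum $\bP_\delta\dv_\delta R^\delta$. The set $U^0([0,T])$ is compact in $\cW$. Therefore the strong convergence above gives, uniformly for $t\leq T$,
\[
\norm{(U^\delta-U^0)(t)}_\cW\leq o(1)+\int_0^t(t-s)^{-1/2}\big(\norm{U^\delta}_\cW+\norm{U^0}_\cW\big)\norm{U^\delta-U^0}_\cW\,ds.
\]
By Gronwall's inequality and continuity, $U^\delta$ exists on $[0,T]$ for small $\delta$ and converges uniformly to $U^0$. Hence
\[
R^\delta(T):=e^{T\Delta_\delta}R^\delta-\int_0^Te^{(T-s)\Delta_\delta}(U^\delta\otimes U^\delta)\,ds\longrightarrow R^0(T)\quad\text{in }\cW.
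\]
By \eqref{inv} at time $\delta^2T$, the function $R^\delta(T)(x,x/\delta)$ belongs to $\cT$. The distance from $R^\infty$ to $\cT$ is thus at most $\norm{R^0(T)-R^\infty}_\cW$. This tends to zero as $T\to\infty$, because $e^{t\Delta_0}V\to\av V$ for each $V\in\cW$.
\end{proof}

We record the case of plane waves. Here $\bP_k$ is the orthogonal projection onto $k^\perp$.

\begin{corollary}\label{plane}
Let $R(x,\phi)=F(b(x),\phi)$, where $b\in\cB^l$ and $F$ is smooth and $2\pi$-periodic in $\phi$. Let $k\in\bZ^n\setminus\{0\}$, and assume that $R(x,k\cdot x/\delta)\in\cT$ for all $\delta>0$. Then, with means taken in $\phi$,
\[
\av R-\frac1{2|k|^2}\av{w\otimes w}\in\cT,\qquad\text{where }w=\bP_k(R-\av R)k.
\]
\end{corollary}

\begin{proof}
Apply Lemma \ref{two} with $R^\delta=R(x,k\cdot y)$. By \eqref{comp}, this function and its first derivatives belong to $\cW$, which gives the convergence of the data. Since $w\perp k$, the nonlinear term vanishes for $\delta=0$, and $U^0=e^{|k|^2t\partial_\phi^2}\partial_\phi w$. Parseval's identity gives the value of the time integral.
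\end{proof}

\subsection{Linearization at the Kolmogorov flow}
Let
\[
\bar u(y,t)=A(t)\sin(y_2)e_1,\qquad A(t)=e^{-t}.
\]
This is a solution of \eqref{lift} for every $\delta$. The linearized equation couples the frequency $k$ only to $k\pm e_2$, and it does not change $\eta$. It therefore splits into the problems
\begin{equation}\label{lin}
z_t-\Delta z+\bP(\bar u\cdot\nabla z+z\cdot\nabla\bar u)=0,\quad\dv z=0,\qquad z=\sum_{m\in\bZ}\hat z_me^{i(\xi+me_2)\cdot y},
\end{equation}
with $\xi=k+\delta\eta\in\bR^n$. A bound in $\ell_1(\bZ)$ that is uniform in $\xi$ gives the same bound in $\cW$, by summation in $k$ and integration in $\eta$. We write $|z|_j^2=\sum_m(1+m^2)^j|\hat z_m|^2$. The symmetric part of $\nabla\bar u$ has norm at most $A/2$, so the energy inequality gives
\begin{equation}\label{half}
|z(t)|_0\leq e^{(A(s)-A(t))/2}|z(s)|_0,\qquad s\leq t.
\end{equation}
For a matrix field $F\in\cW$, let $E_\delta(t,s)F$ be the solution of the linear Volterra equation
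\[
Z(t)=K_\delta(t-s)F-\int_s^tK_\delta(t-\tau)(\bar u\otimes Z+Z\otimes\bar u)\,d\tau.
\]

\begin{lemma}\label{prop}
For $s<t\leq0$ we have, uniformly in $\delta$,
\[
\norm{E_\delta(t,s)}\leq N\big[(t-s)^{-1/2}+A(s)^2\big]e^{(A(s)-A(t))/2}.
\]
Moreover, $E_\delta(t,s)\to E_0(t,s)$ strongly as $\delta\to0$.
\end{lemma}

\begin{proof}
Let $h=A(s)^{-2}\leq1$. If $t-s\leq2h$, the Volterra series gives the bound $N(t-s)^{-1/2}$ in $\ell_1$. Otherwise, we use this bound on $[s,s+h]$, and then the inclusion $\ell_1\subset\ell_2$ and \eqref{half} on $[s+h,t-h]$. For $\tau\leq1$, the norm of $e^{\tau\Delta}$ from $\ell_2$ to $\ell_1$ is at most $N\tau^{-1/4}$. The Volterra series on $[t-h,t]$ therefore brings us back to $\ell_1$ at the cost of a factor $Nh^{-1/4}$. Since $h^{-3/4}\leq A(s)^2$, the estimate follows. The strong convergence holds term by term in the series.
\end{proof}

The next lemma provides a growing solution. The inequality $\sigma>1/4$ is essential: it makes quadratic terms decay, backward in time, faster than the rate in \eqref{half}. For a solution of \eqref{lin} we put $\zeta(t)=\hat z_0(t)\cdot e_2$.

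\begin{lemma}\label{mode}
Let $\xi^*=\frac35e_1$. There are $\sigma\in(\frac14,\frac12)$, $\delta_0>0$, $t_*\leq0$ and $N$ such that, for $|\xi-\xi^*|\leq\delta_0$, the problem \eqref{lin} has a solution $z=z^\xi$ on $(-\infty,t_*]$ with $\zeta(t_*)=1$ and
\begin{equation}\label{grow}
|z(s)|_2\leq Ne^{-\sigma(A(s)-A(t))}|\zeta(t)|,\qquad s\leq t\leq t_*.
\end{equation}
It is the only solution with $\zeta(t_*)=1$ and $|z(s)|_2\to0$ as $s\to-\infty$. The map $\xi\mapsto z^\xi(t)\in\ell_1$ is continuous, and $z^{\xi^*}$ takes values in the span of $e_1,e_2$.
\end{lemma}

\begin{proof}
{\bf Step 1: the Orr-Sommerfeld equation.} The pressure in \eqref{lin} satisfies $\Delta P=-2A\cos(y_2)\partial_1z_2$. Consequently $\varphi=-\Delta z_2$ solves $\varphi_t+A\sin(y_2)\partial_1(\varphi-z_2)=\Delta\varphi$. With $\rho_m=1-|\xi+me_2|^{-2}$, its coefficients obey the real system
\[
\dot\varphi_m=-|\xi+me_2|^2\varphi_m+A(M_\xi\varphi)_m,\qquad
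(M_\xi\varphi)_m=\frac{\xi_1}2(\rho_{m+1}\varphi_{m+1}-\rho_{m-1}\varphi_{m-1}).
\]
For $\xi$ near $\xi^*$ we have $\rho_0<0$ and $\frac15<\rho_m<1$ for $m\neq0$. The operator $M_\xi$ is skew for the form $G_\xi(\varphi,\psi)=\sum\rho_m\varphi_m\bar\psi_m$. Writing $G_\xi(\varphi)=G_\xi(\varphi,\varphi)$, we find
\begin{equation}\label{Gmon}
\frac d{dt}\big[e^{2t}G_\xi(\varphi)\big]=-2e^{2t}\sum_m|\xi+me_2|^2\rho_m^2|\varphi_m|^2.
\end{equation}

{\bf Step 2: an inviscid eigenvalue.} Take $\xi=\xi^*$, and write $M$ and $G$ for $M_\xi$ and $G_\xi$. Then $\rho_0=-\frac{16}9$, $\rho_{\pm1}=\frac9{34}$ and $\rho_{\pm2}=\frac{84}{109}$. We use continued fractions, as in \cite{MS}. For $\nu>0$ and $m\geq1$, let
\[
\tau_m=\frac\nu{\rho_m}+\frac1{\tau_{m+1}}
\]
be given by the corresponding infinite fraction. Its partial quotients exceed $\nu$, so it converges locally uniformly in $\nu$. Also $\tau_m\tau_{m+1}\geq1+\nu^2$. At $\nu=\frac56$,
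\[
\nu\tau_1<\frac{\nu^2}{\rho_1}+\rho_2=\frac{425}{162}+\frac{84}{109}<\frac{32}9=2|\rho_0|.
\]
Since $\nu\tau_1\to\infty$ as $\nu\to\infty$, there is $\nu>\frac56$ with $\nu\tau_1=2|\rho_0|$. Put $h_0=1$, $h_m=-h_{m-1}/\tau_m$ and $h_{-m}=(-1)^mh_m$ for $m\geq1$. This sequence decays exponentially, and $h_{m+1}-h_{m-1}=\nu h_m/\rho_m$ for every $m\in\bZ$. Thus $\phi^+_m=h_m/\rho_m$ and $\phi^-_m=(-1)^m\phi_m^+$ satisfy
\[
M\phi^\pm=\pm\sigma_0\phi^\pm,\qquad\sigma_0=\tfrac3{10}\nu>\tfrac14.
\]

By skewness, $G(\phi^\pm)=0$. The form $G$ is positive definite on $\{\varphi_0=0\}$, so it cannot vanish on a two-dimensional space. We may therefore multiply $\phi^-$ by a constant so that $G(\phi^+,\phi^-)=1$. The vector $\phi=\phi^+-\frac12\phi^-$ has $G(\phi)=-1$. Let $G'$ be the part of $G$ with $m\neq0$. If $G(\psi,\phi)=0$, the Cauchy-Schwarz inequality gives
\[
|\rho_0|\psi_0^2\leq\frac{G'(\phi)}{G'(\phi)+1}\,G'(\psi),
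\]
and so $G(\psi)\geq c|\psi|_0^2$. For real $\varphi$, let $p=G(\varphi,\phi^-)$ and $q=G(\varphi,\phi^+)$. Applying the last bound to $\psi=\varphi-p\phi^+-q\phi^-$, we obtain
\begin{equation}\label{coer}
G_\xi(\varphi)\geq c|\varphi|_0^2-N(p^2+q^2),
\end{equation}
first for $\xi=\xi^*$ and then, with the same $p$ and $q$, for $\xi$ near $\xi^*$.

{\bf Step 3: an invariant cone.} For $\xi$ near $\xi^*$, solve \eqref{lin} from a time $-T<t_*$, with the divergence-free datum in the span of $e_1,e_2$ for which $\varphi(-T)=\phi$. By \eqref{Gmon}, $G_\xi(\varphi)$ stays negative. Hence $|\varphi|_0\leq N|\zeta|$, and \eqref{coer} gives $|\varphi|_0\leq N(|p|+|q|)$. Since $\phi^\pm$ decay exponentially,
\[
|\dot p-\sigma_0Ap|+|\dot q+\sigma_0Aq|\leq N\big(1+A|\xi-\xi^*|\big)|\varphi|_0\leq\epsilon A(|p|+|q|)
\]
for $t\leq t_*$. Here $\epsilon$ is as small as we wish if $\delta_0$ is small and $A(t_*)$ is large. Fix $\sigma$ with $\frac14<\sigma<\min\{\sigma_0,\frac12\}$, and take $2\epsilon<\sigma_0-\sigma$. Initially $p=1$ and $q=-\frac12$. The region $|q|<p$ is invariant, and in it $\dot p\geq\sigma Ap$. Therefore
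\[
p(s)\leq e^{-\sigma(A(s)-A(t))}p(t)\quad(s\leq t),\qquad\int_{-T}^tA|\varphi|_0\,ds\leq N\int_{-T}^tAp\,ds\leq Np(t).
\]
Now write \eqref{lin} as $z_t+\bar u\cdot\nabla z-\Delta z=-A\cos(y_2)z_2e_1-\nabla P$. The right side is at most $NA|\varphi|_0$ in the norm $|\cdot|_2$. The energy estimate for $\partial_2^jz$ gives
\[
\frac d{dt}|\partial_2^jz|_0\leq NA\Big(|\varphi|_0+\sum_{i<j}|\partial_2^iz|_0\Big),\qquad j=0,1,2.
\]
By induction on $j$, we get $|z(t)|_2\leq Np(t)$. As $p\leq N|\zeta|$, this proves \eqref{grow} on $[-T,t_*]$, with $N$ independent of $T$ and $\xi$. We divide by $\zeta(t_*)$ and let $T\to\infty$. By \eqref{grow} and the equation, the Arzel\`a-Ascoli theorem gives a limit in $\ell_1$, locally uniformly in time. This limit is $z^\xi$. For $\xi=\xi^*$ the whole construction is planar.

{\bf Step 4: uniqueness.} For the difference of two solutions, $\varphi_0(t_*)=0$, so $G_\xi(\varphi(t_*))\geq0$. On the other hand, $e^{2t}G_\xi(\varphi)\to0$ as $t\to-\infty$. By \eqref{Gmon}, $\varphi\equiv0$. Then $z_2=0$, so $|z|_0$ is nonincreasing, and $z=0$. Continuity in $\xi$ follows from uniqueness and the compactness used in Step 3.
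\end{proof}

\section{Navier-Stokes equations on two-dimensional tori}\label{sec2d}

In this section we prove Theorem \ref{thm2d}. The norm and the inner product of $H$, for the normalized measure, are denoted by $|\cdot|$ and $(\cdot,\cdot)$. We write $B(v,w)=\bP(v\cdot\nabla w)$. Constants depend only on $\Lambda$, $f$ and $a$.

The operator $-\Delta$ has at most $N\mu$ eigenvalues below $3\mu$. Hence there is $g=g(\Lambda)>0$ such that for every $\mu\geq1$ we can choose $\lambda\in[\mu,2\mu]$ at distance at least $g$ from the spectrum. We assume that $\mu$ is large, and we put
\[
D=-\Delta-\lambda,\qquad\kappa=\sqrt\lambda,\qquad\ell=\log\lambda,\qquad\varrho=\ell/\kappa.
\]
Let $\Pi$ be the projection onto the finite-dimensional space $H_-$ spanned by the eigenfunctions on which $D$ is negative. The nonlinear term conserves both energy and enstrophy, so
\begin{equation}\label{cons}
(B(W,W),DW)=0.
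\end{equation}
It also vanishes on eigenfunctions of the Laplacian. The next lemma is a quantitative form of this fact.

\begin{lemma}\label{null}
For $W\in H\cap H^2$,
\[
|B(W,W)|\leq N\kappa^{-3/2}\big(\kappa|W|+|DW|\big)|DW|.
\]
\end{lemma}

\begin{proof}
If $\omega=\operatorname{curl}W$, then $\operatorname{curl}B(W,W)=W\cdot\nabla\omega$. Symmetrizing the Fourier series of this product, we get
\[
|\widehat{B(W,W)}(k)|\leq\sum_{\xi+\eta=k}\frac{|\xi\wedge\eta|\,\big||\xi|^2-|\eta|^2\big|}{2|k||\xi||\eta|}\,|\hat W(\xi)||\hat W(\eta)|.
\]
Since $|\xi\wedge\eta|\leq|k|\min\{|\xi|,|\eta|\}$, the fraction is at most
\[
\big||\xi|-|\eta|\big|\leq\kappa^{-1}\big||\xi|^2-\lambda\big|+\kappa^{-1}\big||\eta|^2-\lambda\big|.
\]
Young's inequality gives $|B(W,W)|\leq2\kappa^{-1}\norm{\hat W}_{\ell_1}|DW|$. The annulus $j\leq|\xi|<j+1$ contains at most $N(j+1)$ frequencies, and so
\[
\sum_\xi\frac1{\lambda+(|\xi|^2-\lambda)^2}\leq N\sum_{0\leq j\leq2\kappa}\frac{\kappa}{\lambda(1+(j-\kappa)^2)}+N\sum_{j>2\kappa}j^{-3}\leq\frac N\kappa.
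\]
By the Cauchy-Schwarz inequality, $\norm{\hat W}_{\ell_1}\leq N\kappa^{-1/2}(\kappa|W|+|DW|)$. The lemma follows.
\end{proof}

Let $I=[-(\ell+1)/\lambda,0]$. We choose a smooth function $\chi$ on $(-\infty,0]$, supported in $I$, such that
\begin{equation}\label{chi}
\chi=1\ \text{on }[-\ell/\lambda,0],\qquad|\chi|+\lambda^{-1}|\chi'|\leq N\ell,\qquad\int_I\chi\,dt=0.
\end{equation}
To construct it, take a standard cutoff and subtract a bump of height comparable to $\ell$ on the first subinterval of length $1/\lambda$. Note that $\int|\chi|\,dt\leq N\ell/\lambda$. We look for a solution of the form
\[
u=\chi(t)a+e^{-\lambda t}W.
\]
Then \eqref{NS} is the case $\vartheta=1$ of
\begin{equation}\label{Weq}
W_t+DW=\vartheta\big[\Phi-e^{-\lambda t}B(W,W)-\chi LW\big],
\end{equation}
where
\[
LW=B(a,W)+B(W,a),\qquad\Phi=e^{\lambda t}\big[f-\chi'a+\chi\Delta a-\chi^2B(a,a)\big].
\]
On the subinterval where $\chi$ varies, $e^{\lambda t}\leq1/\lambda$ and hence $|\Phi|\leq N\ell$. Elsewhere $|\Phi|\leq Ne^{\lambda t}$. Therefore
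\begin{equation}\label{Phi}
\int_{-\infty}^0|\Phi|^2\,dt\leq N\varrho^2.
\end{equation}

Let $T\geq1$, $\vartheta\in[0,1]$ and $z\in H_-$. By the standard two-dimensional theory \cite{CF}, \eqref{Weq} has a unique strong solution on $[-T,0]$ with $W(-T)=z$. It depends continuously on $(\vartheta,z)$ in $C([-T,0],H^1)\cap L_2((-T,0),H^2)$. We define the continuous function $Y=Y(\vartheta,z)\geq0$ by
\[
Y^2=\big||D|^{1/2}z\big|^2+\big||D|^{1/2}W(0)\big|^2+\int_{-T}^0|DW|^2\,dt.
\]

\begin{lemma}\label{apriori}
There is $N_0$, independent of $\lambda$, $T$ and $\vartheta$, such that the following holds for large $\lambda$. If $\Pi W(0)=0$ and $Y\leq\ell\varrho$, then
\[
Y+\sup_{[-T,0]}|W|\leq N_0\varrho.
\]
\end{lemma}

\begin{proof}
Replace $W$ by $W+\epsilon a$ in \eqref{cons} and collect the terms of order $\epsilon$. This gives
\[
(LW,DW)=-(B(W,W),Da)=(B(W,Da),W)=:Q(W).
\]
Since $\norm{\nabla Da}_{L_\infty}\leq N\lambda$, the quadratic form $Q$ has norm at most $N\lambda$ on $H$. We test \eqref{Weq} with $DW$. The form $(DW,W)$ equals $-||D|^{1/2}z|^2$ at $t=-T$, and it equals $||D|^{1/2}W(0)|^2$ at $t=0$. By \eqref{cons} and \eqref{Phi},
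\[
Y^2\leq N\varrho^2+2\Big|\int_I\chi\,Q(W)\,dt\Big|.
\]
Put $M=\sup_I|W|$ and $d=\sup_I|W-W(0)|$. As $\chi$ has integral zero, we may replace $Q(W)$ by $Q(W)-Q(W(0))$ in the last integral. Using also $|D|\geq g$, we obtain
\begin{equation}\label{Yest}
Y^2\leq N\varrho^2+N\ell Md,\qquad M\leq NY+d.
\end{equation}

We estimate $d$ by integrating \eqref{Weq} over $I$, whose length is at most $2\ell\kappa^{-2}$. First,
\[
\int_I\big(|DW|+|\Phi|\big)\,dt\leq N\ell^{1/2}\kappa^{-1}(Y+\varrho).
\]
Next, $|LW|\leq N|\nabla W|\leq N(\kappa|W|+|DW|)$, so
\[
\int_I|\chi||LW|\,dt\leq N\ell^2\kappa^{-1}(M+Y).
\]
Finally, $e^{-\lambda t}\leq e\kappa^2$ on $I$. By Lemma \ref{null} and the assumption $Y\leq\ell^2/\kappa$,
\[
\int_Ie^{-\lambda t}|B(W,W)|\,dt\leq N\kappa^{1/2}\big(\ell^{1/2}MY+Y^2\big)\leq N\ell^3\kappa^{-1/2}(M+Y).
\]
Thus $d\leq N\ell^3\kappa^{-1/2}(M+Y+\varrho)$. For large $\lambda$, the second inequality in \eqref{Yest} now gives $M\leq N(Y+\varrho)$. The first one then gives
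\[
Y^2\leq N\varrho^2+N\ell^4\kappa^{-1/2}(Y+\varrho)^2.
\]
Hence $Y+M\leq N\varrho$. To the left of $I$ we have $\frac12\frac d{dt}|W|^2=(\Phi-DW,W)$. As $|W|\leq g^{-1}|DW|$, the right side has $L_1$ norm at most $N\varrho^2$. This extends the bound for $|W|$ to $[-T,0]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2d}]
Take $\mu$ so large that Lemma \ref{apriori} applies and $\ell>N_0$. For fixed $T\geq1$, the set
\[
\mathcal O=\{(\vartheta,z)\in[0,1]\times H_-:\ Y(\vartheta,z)<\ell\varrho\}
\]
is bounded and relatively open. By Lemma \ref{apriori}, the continuous map $\Psi(\vartheta,z)=\Pi W(0)\in H_-$ has no zero on the relative boundary of $\mathcal O$. The Brouwer degree of $\Psi(\vartheta,\cdot)$ on the corresponding slice of $\mathcal O$ is therefore independent of $\vartheta$. For $\vartheta=0$ the map is $z\mapsto e^{-TD}z$, and the slice contains $0$, so the degree is one. Consequently there is a solution $W_T$ of \eqref{Weq} with $\vartheta=1$ that satisfies the conclusion of Lemma \ref{apriori}.

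We now keep $\lambda$ fixed and let $T\to\infty$. By the bound for $Y$, each unit time interval contains a time at which $W_T$ is bounded in $H^2$, independently of $T$. The two-dimensional estimates then bound $W_T$ in $C([-j,0],H^1)\cap L_2((-j,0),H^2)$, and $\partial_tW_T$ in $L_2((-j,0),H)$, for every $j$. A subsequence converges in $H$, locally uniformly in time, to a strong solution $W$ on $(-\infty,0]$. It satisfies
\[
\sup_{t\leq0}|W(t)|\leq N_0\varrho,\qquad|\nabla W(0)|^2=\lambda|W(0)|^2+(DW(0),W(0))\leq N\ell^2.
\]
Then $u=\chi a+e^{-\lambda t}W$ is an ancient solution with $u(0)-a=W(0)$. Interpolation gives the first estimate of the theorem. The second follows because $|\chi(t)|\leq Ne^{\lambda|t|}$ by \eqref{chi}. The last assertion follows by letting $\mu\to\infty$, since smooth fields are dense in $H$.
\end{proof}

\section{Navier-Stokes equations in all dimensions}\label{secnd}

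We return to the notation of Section \ref{pre}. The first lemma constructs ancient solutions of \eqref{lift} that leave $\bar u$ with a prescribed amplitude $b\in\cB$. For $t\leq t_*$, define
\[
Z^\delta(x,y,t)=\operatorname{Re}\int_{|\delta\eta|\leq\delta_0}e^{i\eta\cdot x}\sum_m\hat z_m^{\,\xi^*+\delta\eta}(t)\,e^{i(\xi^*+me_2)\cdot y}\,d\hat b(\eta).
\]
By Lemma \ref{mode}, $Z^\delta$ solves the linearization of \eqref{lift} at $\bar u$, and
\begin{equation}\label{Zest}
\norm{Z^\delta(t)}_\cW\leq N\norm b_\cF\,e^{-\sigma A(t)}.
\end{equation}
Moreover, $Z^\delta(t)\to Z^0(t)=b(x)Z(y,t)$ in $\cW$, where $Z=\operatorname{Re}z^{\xi^*}$. We fix $\gamma\in(\frac12,2\sigma)$.

\begin{lemma}\label{ancient}
There is $t_b\leq t_*$, depending only on an upper bound for $\norm b_\cF$, such that for each $\delta$ the equation \eqref{lift} has a unique solution on $(-\infty,t_b]$ of the form
\[
U^\delta=\bar u+Z^\delta+r^\delta,\qquad\norm{r^\delta(t)}_\cW\leq e^{-\gamma A(t)}.
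\]
For each $t\leq t_b$ we have $U^\delta(t)\to U^0(t)$ in $\cW$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Since $\gamma>\frac12$, the bounds in the proof of Lemma \ref{prop} show that there is no contribution from $t=-\infty$. The equation for $r=r^\delta$ is therefore
\[
r(t)=-\int_{-\infty}^tE_\delta(t,s)\big[(Z^\delta+r)\otimes(Z^\delta+r)\big](s)\,ds.
\]
For $\alpha>\frac12$ and $t\leq0$, Lemma \ref{prop} gives
\[
\int_{-\infty}^t\norm{E_\delta(t,s)}\,e^{-\alpha A(s)}\,ds\leq N(\alpha)A(t)^2e^{-\alpha A(t)}.
\]
We use this with $\alpha=2\sigma$ to estimate the right side of the equation, and with $\alpha=\sigma+\gamma$ to estimate differences. Both exponents exceed $\gamma$. In view of \eqref{Zest}, the right side is a contraction of the unit ball for the norm $\sup_{t\leq t_b}e^{\gamma A(t)}\norm{r(t)}_\cW$, uniformly in $\delta$, provided $A(t_b)$ is large. Each Picard iterate converges at every time as $\delta\to0$, by Lemma \ref{prop} and dominated convergence. The same is then true of the fixed point.
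\end{proof}

When $b$ is a constant $\beta\in\bR$, we denote $U^0$ by $u^\beta(y,t)$. It is a planar Navier-Stokes flow with mean zero and with periods $10\pi/3$ in $y_1$ and $2\pi$ in $y_2$. It therefore extends smoothly to all $t\in\bR$. The contraction above is polynomial in $(\beta,r)$, so $u^\beta$ depends smoothly on $\beta$. By the two-dimensional theory, applied to the equation and to its derivatives in $\beta$, all derivatives of $u^\beta$ in $(y,\beta)$ decay exponentially as $t\to+\infty$, locally uniformly in $\beta$. We can thus define the smooth matrix-valued function
\[
\Sigma(\beta)=\int_{-\infty}^\infty\av{u^\beta\otimes u^\beta-\bar u\otimes\bar u}\,dt,\qquad\Sigma(0)=0.
\]

\begin{lemma}\label{first}
For every $b\in\cB$ we have $-\Sigma(b)\in\cT$.
\end{lemma}

\begin{proof}
By Duhamel's formula from $t=-\infty$, we have $U^\delta(t_b)=\bP_\delta\dv_\delta R^\delta$, where
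\[
R^\delta=-A(t_b)\cos(y_2)\,e_1\otimes e_2-\int_{-\infty}^{t_b}e^{(t_b-s)\Delta_\delta}\big(U^\delta\otimes U^\delta-\bar u\otimes\bar u\big)\,ds.
\]
By Lemma \ref{ancient} and dominated convergence, $R^\delta\to R^0$ in $\cW$. For $\delta>0$, the function $\delta^{-1}U^\delta(x,x/\delta,t_b+t/\delta^2)$ is an ancient solution that satisfies \eqref{past} with $\kappa=1/\delta$. Hence $R^\delta(x,x/\delta)\in\cT$.

By uniqueness, $U^0(x,y,t)=u^{b(x)}(y,t)$ for $t\leq t_b$. By \eqref{comp}, this formula extends $U^0$ to a global solution that decays exponentially in $\cW$. Lemma \ref{two}, with initial time $t_b$, shows that $-\Sigma(b)-\int_{t_b}^\infty\av{\bar u\otimes\bar u}\,dt$ belongs to $\cT$. The last integral is a constant matrix.
\end{proof}

To reach large fields we need to know that $\Sigma$ is unbounded.

\begin{lemma}\label{large}
We have $\Sigma=\operatorname{diag}(\Sigma_1,\Sigma_2,0,\dots,0)$, where $\Sigma_1\leq0\leq\Sigma_2$ and $\sup_\beta\Sigma_2(\beta)=\infty$.
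\end{lemma}

\begin{proof}
The symmetry $u\mapsto(u_1,-u_2)(y_1+5\pi/3,\pi-y_2)$ preserves $\bar u$ and the coefficient $\zeta$. By the uniqueness assertions in Lemmas \ref{mode} and \ref{ancient}, it preserves $Z$ and $u=u^\beta$. Hence $\av{u_1u_2}=0$, and $\Sigma$ is diagonal. Clearly $\Sigma_2=\int\av{u_2^2}\,dt\geq0$.

Since $u$ is divergence-free with mean zero, $u_1$ has mean zero in $y_2$ for each $y_1$. Thus $\av{u_1^2}\leq\av{|\nabla u|^2}$, with equality when $u=\bar u$. The energy identity gives
\[
\Sigma_1\leq\lim_{s\to-\infty}\int_s^\infty\av{|\nabla u|^2-|\nabla\bar u|^2}\,dt=\frac12\lim_{s\to-\infty}\av{|u(s)|^2-|\bar u(s)|^2}=0.
\]

It remains to show that $\Sigma_2$ is unbounded. Let $\zeta$ be the coefficient of $z^{\xi^*}$. By \eqref{half} and \eqref{grow},
\begin{equation}\label{zlow}
|\zeta(t)|\leq Ne^{(A(s)-A(t))/2}|\zeta(s)|,\qquad s\leq t\leq t_*.
\end{equation}
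In particular, $\zeta$ does not vanish. Given $t_0\leq t_*$ and $\epsilon\in(0,1)$, choose $\beta=\epsilon A(t_0)/|\zeta(t_0)|$. Write $u=\bar u+\beta Z+r$ on $(-\infty,t_0]$, and put $X=\av{|r|^2}^{1/2}$. Since $\norm{Z(t)}_{C^1}\leq N|\zeta(t)|$, the energy estimate for $r$ is
\[
X'\leq\big(\tfrac12A+N\beta|\zeta|\big)X+N\beta^2|\zeta|^2.
\]
By \eqref{grow}, $\int_{-\infty}^{t_0}\beta|\zeta|\,dt\leq N\epsilon$, and $\beta|\zeta(t)|\leq N\epsilon A(t)$ for $t\leq t_0$. Also $e^{A/2}X\to0$ as $t\to-\infty$. Gronwall's inequality, \eqref{grow} and the condition $2\sigma>\frac12$ now give
\[
X(t)\leq N\beta^2\int_{-\infty}^te^{(A(s)-A(t))/2}|\zeta(s)|^2\,ds\leq\frac{N\beta^2|\zeta(t)|^2}{A(t)}\leq N\epsilon\beta|\zeta(t)|.
\]
On the other hand, $\av{Z_2^2}\geq|\zeta|^2/2$. We fix $\epsilon$ small, independently of $t_0$, and get $\av{u_2^2}\geq\beta^2|\zeta|^2/4$ for $t\leq t_0$. On the interval where $A(t_0)\leq A(t)\leq A(t_0)+1$, we have $\beta|\zeta(t)|\geq cA(t_0)$ by \eqref{zlow}. This interval has length at least $1/(2A(t_0))$. Therefore $\Sigma_2(\beta)\geq cA(t_0)$, and we let $t_0\to-\infty$.
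\end{proof}

\begin{lemma}\label{all}
The set $\cT$ contains every symmetric matrix with entries in $\cB$.
\end{lemma}

\begin{proof}
{\bf Step 1.} Let $\theta=e_1-e_2$. We claim that
\begin{equation}\label{line}
h\,\theta\otimes\theta\in\cT\qquad\text{for all }h\in\cB.
\end{equation}
Put $k=e_1+e_2$ and $g=(\Sigma_2-\Sigma_1)/2$. By Lemma \ref{large}, $g$ is unbounded, $|\Sigma|\leq2g$, and $-\bP_k\Sigma k=g\theta$.

Fix $\beta\in\bR$ and a function $p\in\cB$ with values in $[\frac18,\frac12]$. Let $\psi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\epsilon>0$, define
\[
b(x,\phi)=\beta\Big[\psi\Big(\frac\phi\epsilon\Big)-\psi\Big(\frac{\phi-2\pi p(x)}\epsilon\Big)\Big],\qquad0\leq\phi\leq2\pi,
\]
and extend it periodically in $\phi$. If $F$ is continuous and $F(0)=0$, then $\av{F(b)}=p(x)F(\beta)+O(\epsilon)$, where the error does not depend on $x$. The function $b(x,k\cdot x/\delta)$ belongs to $\cB$. By Lemma \ref{first}, Corollary \ref{plane} applies to $R=-\Sigma(b)$, with $w=(g(b)-\av{g(b)})\theta$. Since $\cT$ is closed, we can let $\epsilon\to0$ and conclude that
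\[
-p\,\Sigma(\beta)-\tfrac14g(\beta)^2p(1-p)\,\theta\otimes\theta\in\cT.
\]
Now take $p=\frac14-8h/g(\beta)^2$, which is allowed when $g(\beta)$ is large. After removing a constant matrix, we obtain
\[
h\,\theta\otimes\theta+\frac{8h\,\Sigma(\beta)+16h^2\,\theta\otimes\theta}{g(\beta)^2}\in\cT.
\]
Letting $g(\beta)\to\infty$ proves \eqref{line}.

{\bf Step 2.} Let $\cT'$ be the set of matrices $S$ with entries in $\cB$ such that $S+h\,\theta\otimes\theta\in\cT$ for all $h\in\cB$. By Step 1, $0\in\cT'$. Let $e\in\bZ^n$ be neither parallel nor orthogonal to $\theta$, and now put $k=|e|^2\theta-(\theta\cdot e)e$. Then $k\cdot\theta\neq0$, and $\bP_k\theta$ is a nonzero multiple of $e$. For $S\in\cT'$ and $b,h\in\cB$, Corollary \ref{plane} applies to
\[
R=S+(h+b\sin\phi)\,\theta\otimes\theta,\qquad w=b\sin\phi\,(k\cdot\theta)\,\bP_k\theta.
\]
It shows that $S-c\,b^2\,e\otimes e\in\cT'$, with a constant $c=c(e)>0$. Every $v\in\cB$ equals $-cb^2$ up to a constant: take $b=\sqrt{(C-v)/c}$ with $C>\sup v$. Hence $S+v\,e\otimes e\in\cT'$ for all $v\in\cB$. The directions of the admissible vectors $e$ are dense, so finitely many of the matrices $e\otimes e$ span the symmetric matrices. Repeating the argument finitely many times proves the lemma.
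\end{proof}

We can now prove the remaining results.

\begin{proof}[Proof of Theorem \ref{thmnd}]
Let $R=\Delta^{-1}(\nabla a+(\nabla a)^T)$, so that $\bP\dv R=a$. In the periodic case the entries of $R$ belong to $\cB$. In the Schwartz case $\hat R\in L_1(\bR^n)$, so $R$ is a limit in $\cF$ of symmetric Schwartz matrices. In both cases $R\in\cT$ by Lemma \ref{all}. Choose $R_j\to R$ in $\cF$ with $a_j=\bP\dv R_j\in\cG$, and let $v$ and $v_j$ be the solutions with data $a$ and $a_j$.

Fix $T>0$ so small that $v$ exists on $[0,T]$, that $v(T)$ is close to $a$ in $C^m$, and that the matrix $R(T)$ of \eqref{Rt} is close to $R$ in $\cF$. By Lemma \ref{stab}, $v_j$ exists on $[0,T]$ for large $j$, and $R_j(T)\to R(T)$ in $\cF$. Along a subsequence, $v_j(t)\to v(t)$ in $\cF$ for some $t<T$. By smoothing and continuous dependence, $v_j(T)\to v(T)$ in $C^m$. Moreover,
\[
\norm{v_j(T)-a}_{\BMO^{-1}}\leq N\norm{R_j(T)-R}_{L_\infty}\leq N\norm{R_j(T)-R}_\cF.
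\]
Since $v_j(T)\in\cG$, the theorem follows by taking $T$ small and then $j$ large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Assertion (i) follows from Theorem \ref{thmnd} by mollification. For (ii) we use two facts from \cite[Section 2]{Phan}: $\bP$ is bounded on $L_{p_1\cdots p_n}(\bR^n)$, and under \eqref{crit} this space embeds continuously in $\BMO^{-1}(\bR^n)$. Functions with Fourier transform in $C_c^\infty(\bR^n\setminus\{0\})$ are dense in $L_{p_1\cdots p_n}(\bR^n)$. Applying $\bP$, we see that divergence-free Schwartz fields are dense in $PL_{p_1\cdots p_n}(\bR^n)$. The embedding and Theorem \ref{thmnd} then give the approximation. If $a$ is small, the approximating data are bounded and are small in $\BMO^{-1}$. By the theorem of Koch and Tataru \cite{KT}, their solutions are smooth for all positive times as well.
\end{proof}

\end{document}
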